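\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\fg}{\mathfrak g}

\title[Periodic operators on hyperbolic $5$-space]{Periodic Schr\"odinger Operators on Five-Dimensional Hyperbolic Space Have No Eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

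\begin{document}

\begin{abstract}
We prove that a Schr\"odinger operator on hyperbolic $5$-space, with a bounded potential that is periodic under a cocompact lattice, has no eigenvalues. Consequently, the Laplacian on the universal cover of a closed conformally hyperbolic $5$-manifold has no eigenvalues. A part of the argument gives the same results in dimension three.

In place of the complex quasi-momenta of Thomas we use finite-dimensional representations of $\mathrm{Spin}(n,1)$. We show that an eigenvalue survives every such twist, while large spinorial twists leave no room for it.
\end{abstract}

\maketitle

\section{INTRODUCTION}

A Schr\"odinger operator on Euclidean space with a bounded periodic potential has no eigenvalues. This goes back to Thomas \cite{Th}, who continued the quasi-momentum into the complex domain (see \cite{Ku} for a survey). On other coverings of compact manifolds eigenvalues do occur \cite{KOS}. It is an old problem whether they can occur on the universal cover of a closed negatively curved manifold (see \cite{SY,Su,BMP}). Ballmann, Mukherjee and Polymerakis \cite{BMP} exclude them for the Laplacian when the cover is asymptotically harmonic. For general periodic potentials the problem has remained open even on real hyperbolic space, where Floquet theory is not available. Recent discussions can be found in \cite{Bo,HLMSU}.

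More is known for discrete operators. Periodic operators on trees can have eigenvalues, and the corresponding atoms of the density of states are given by a dimension count \cite{Ao,BGM}. Regular hyperbolic tilings have no eigenvalues \cite{Na}, and neither do Cayley graphs of torsion-free hyperbolic groups \cite{BMM}. These results use that the operator has finitely many degrees of freedom per period, which is not the case for a differential operator.

In this paper we settle the problem for hyperbolic space of dimension five and, along the way, of dimension three.

\begin{theorem}\label{main}
Let $n\in\{3,5\}$, let $\Gamma$ be a cocompact lattice of isometries of $\mathbb H^n$, and let $V\in L^\infty(\mathbb H^n)$ be real and $\Gamma$-invariant. Then $-\Delta+V$ has no eigenvalues on $L^2(\mathbb H^n)$.
\end{theorem}

\begin{corollary}\label{conf}
If a smooth metric on a closed manifold of dimension $3$ or $5$ is conformal to a hyperbolic metric, then the Laplacian on the universal cover has no eigenvalues.
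\end{corollary}

There is no smallness, symmetry or arithmeticity assumption. We do not treat the remaining dimensions (see Remark~\ref{limits}), and we do not address singular continuous spectrum.

\subsection{TWISTED EIGENSPACES}

Let $n\ge3$, $G=\mathrm{Spin}(n,1)$, $K=\mathrm{Spin}(n)$ and $X=G/K=\mathbb H^n$, with base point $o$. We write $\fg=\mathfrak k\oplus\mathfrak p$ for the Cartan decomposition and $|g|=d(o,go)$. We replace $\Gamma$ by the preimage in $G$ of its orientation-preserving subgroup. After subtracting a constant from $V$, the question is whether $T=-\Delta+V$ has a kernel in $L^2(X)$.

Let $(\rho,\cV)$ be a finite-dimensional complex representation of $G$. We give $\cV$ an inner product for which $\rho(K)$ is unitary and $\rho(\mathfrak p)$ is self-adjoint.

\begin{definition}
The \emph{twisted eigenspace} $\cN_\rho$ consists of the functions $f:X\to\cV$ that solve $Tf=0$ componentwise and for which $F(g)=\rho(g)^{-1}f(go)$ is square integrable on $G$.
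\end{definition}

For the trivial representation, $\cN_1$ is the $L^2$ kernel of $T$. The map $f\mapsto F$ identifies $\cN_\rho$ with a subspace of
\[
\mathcal H_\rho=\{F\in L^2(G;\cV)\mid F(g\kappa)=\rho(\kappa)^{-1}F(g)\text{ for }\kappa\in K\}
\]
that is invariant under left translation by $\Gamma$. We write $\Tr$ for the von Neumann trace of $\Gamma$-equivariant operators and $\dim_\Gamma$ for the associated dimension \cite{Lu1}. Thus $\Tr B^*B=\int_{\Gamma\backslash G}\int_G|B(g,h)|^2\,dh\,dg$, where $|\cdot|$ is the Hilbert--Schmidt norm of a matrix. Up to normalization, $\dim_\Gamma\cN_1$ is the mass of the density of states at zero.

\subsection{MAIN RESULTS}

Theorem~\ref{main} follows from two opposite estimates. Let $\rho'$ denote the composition of $\rho$ with the automorphism of $G$ induced by a reflection.

\begin{theorem}\label{persist}
Let $n\ge3$ and suppose that $\cN_1\ne0$. Then there is $c>0$ such that, for every $\rho$,
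\[
\dim_\Gamma\cN_\rho+\dim_\Gamma\cN_{\rho'}\ge c\dim\rho .
\]
\end{theorem}

For odd $n$ and $k\in\frac12\mathbb N$, let $\rho_k^\pm$ be the irreducible representation with highest weight $(k,\dots,k,\pm k)$. Then $(\rho_k^+)'\cong\rho_k^-$. For $n=3,5$ these are the $2k$-th symmetric powers of the two half-spin representations.

\begin{theorem}\label{small}
Let $n\in\{3,5\}$. There is $\epsilon\in\{0,\frac12\}$ such that $\dim_\Gamma\cN_{\rho_k^\pm}=o(\dim\rho_k^\pm)$ as $k\to\infty$ in $\mathbb N+\epsilon$.
\end{theorem}

Theorem~\ref{persist} is an analog, for differential operators, of one inequality in L\"uck's question on twisted $L^2$-Betti numbers \cite{Lu2}. That question concerns matrices over group rings, and was answered for sofic groups in \cite{BJ} and for locally indicable groups in \cite{KS}. Our proof combines a cut along random hyperplanes with a holomorphic deformation of $\rho\oplus\rho'$. Dimension counts along invariant cuts appear in \cite{BSV}, and our deformation is a random, iterated form of bending \cite{JM}. The use of subharmonicity follows \cite{CS,Br}.

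Theorem~\ref{small} rests on the fact that the Laplacian twisted by $\rho_k^\pm$ is a normal operator. The part of its spectrum in a fixed bounded set has dimension of order $k^{n-4}\dim\rho_k^\pm$. For $n=3$ this is already $o(\dim\rho_k^\pm)$. For $n=5$ it is too large, and we must use periodicity to show that $V$ acts on that part essentially as its mean. We do this with a microlocal lift and Ratner's theorem, in the spirit of \cite{Ze,NV}.

Section 2 collects the auxiliary results, and Section 3 contains the proofs of the theorems.

\section{AUXILIARY RESULTS}

We use $C$ and $c$ for positive constants that may change from line to line. For singular values and min-max arguments in von Neumann algebras we refer to \cite{FK}.

\subsection{A DISCRETE MODEL}

Choose an open ball $U\subset X$ and $\chi\in C_c^\infty(U)$ with $\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}x)=1$. Let $E=\{v\in L^2(U)\mid Tv=0\}$, with inclusion $\iota:E\to L^2(U)$. For $s\in\Gamma$ define $A_s:E\to L^2(U)$ by $(A_sv)(x)=(\chi v)(s^{-1}x)$. This vanishes for $s$ outside a finite set $S$. Let $r$ be the right regular representation of $\Gamma$. For a representation $\pi$ of $\Gamma$ put
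\begin{equation}\label{Api}
A_\pi=\iota\otimes1\otimes1-\sum_{s\in S}A_s\otimes\pi(s)\otimes r(s).
\end{equation}
For trivial $\pi$ we write $A$, so that $(Av)_\gamma=v_\gamma-\sum_sA_sv_{\gamma s}$ for $v\in\ell^2(\Gamma;E)$.

\begin{lemma}\label{model}
\begin{enumerate}[label=\roman*.]
\item The $m$-th singular value of $A_s$ is at most $C\exp(-cm^{1/(n+1)})$.
\item $\ker A_\rho$ and $\cN_\rho$ are isomorphic Hilbert $\Gamma$-modules.
\end{enumerate}
\end{lemma}

\begin{proof}
Insert $m$ equally spaced concentric balls between $U$ and a smaller ball containing the support of $\chi$. By Caccioppoli's inequality, restriction of solutions from one ball to the next has norm at most $Cm$ from $L^2$ to $H^1$. By Weyl's bound for Neumann eigenvalues, it is therefore within $\frac12$ of an operator of rank $Cm^n$ on $L^2$. Composing, $A_s$ is within $C2^{-m}$ of an operator of rank $Cm^{n+1}$. This gives (i).

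For (ii), send $f\in\cN_\rho$ to $v_\gamma=\rho(\gamma)^{-1}f(\gamma\,\cdot)|_U$. Conversely, given $v$, put $f(x)=\sum_\gamma\rho(\gamma)(\chi v_\gamma)(\gamma^{-1}x)$. The equation $A_\rho v=0$ says exactly that $v_\gamma=\rho(\gamma)^{-1}f(\gamma\,\cdot)|_U$ for all $\gamma$, and then $Tf=0$. Both maps are bounded and equivariant.
\end{proof}

The next lemma trades an exact eigenfunction for a very accurate approximate one with some exponential decay.

\begin{lemma}\label{quasi}
Suppose that $\cN_1\ne0$. There is $c_0>0$ such that for every sufficiently small $\varepsilon>0$ there is a finitely supported $w:\Gamma\to E$ with $\|w_1\|\ge c_0$ and
\[
\sum_\gamma e^{\varepsilon|\gamma|}\|w_\gamma\|^2\le1,\qquad
\sum_\gamma e^{\varepsilon|\gamma|}\|(Aw)_\gamma\|^2\le\exp\big(-c_0\varepsilon^{-1/(n+1)}\big).
\]
\end{lemma}

\begin{proof}
By Crofton's formula \cite{Ro}, there is an invariant measure on hyperplanes that gives mass $\varepsilon d(x,y)$ to those separating $x$ from $y$. Let $\omega$ be a Poisson process with this intensity. Write $\gamma\sim\gamma'$ if no hyperplane of $\omega$ separates $\gamma o$ from $\gamma'o$. Then $\mathbb P(\gamma\sim1)=e^{-\varepsilon|\gamma|}$. Equivariant random operators on $\ell^2(\Gamma;E)$ carry the trace $\tau(B)=\E\tr B(1,1)$.

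Write $B=A^*A=\sum_{s\in S'}B_s\otimes r(s)$, with $S'$ finite and symmetric. Let $B^\omega\ge0$ be obtained from $B$ by deleting the entries between different classes. By Lemma~\ref{model}(i), for each $m$ there is a subspace $E_m\subseteq E$ of dimension at most $m$ such that all $B_s$ with $s\neq1$ have norm at most $\sigma=C\exp(-cm^{1/(n+1)})$ on $E_m^\perp$. Let $J$ be the set of $\gamma$ with $\gamma\not\sim\gamma s$ for some $s\in S'$, and let $q$ be the projection onto $\ell^2(J;E_m)$. Then
\[
\tau(q)\le C\varepsilon m,\qquad\|(B-B^\omega)(1-q)\|\le C\sigma .
\]

Let $P\ne0$ be the projection onto $\ker A$, and let $P^\omega=P\wedge(1-q)$. Then $\tau(P-P^\omega)\le\tau(q)$ and $\|B^\omega P^\omega\|\le C\sigma$. Fix a unit vector $\xi=\delta_1\otimes e$ with $\|P\xi\|^2=2\beta>0$. Taking $m=\lfloor c/\varepsilon\rfloor$ with $c$ small, we get $\E\|P^\omega\xi\|^2\ge\beta$.

Let $Q$ be the spectral projection of $B^\omega$ for $[0,\sqrt\sigma]$, and put $u=Q\xi$. Since $\|(1-Q)P^\omega\|\le C\sqrt\sigma$, we have $\|u\|\ge\|P^\omega\xi\|-C\sqrt\sigma$. The vector $u$ is supported on the class of $1$. Hence $\|Au\|^2=\langle B^\omega u,u\rangle\le\sqrt\sigma$.

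Set $w=\E u$. Then $\langle w_1,e\rangle=\E\|u\|^2\ge\beta/2$ for small $\varepsilon$. The events $u_\gamma\ne0$ and $(Au)_\gamma\ne0$ have probability at most $e^{-\varepsilon|\gamma|}$ and $Ce^{-\varepsilon|\gamma|}$, respectively. By Cauchy--Schwarz,
\[
e^{\varepsilon|\gamma|}\|w_\gamma\|^2\le\E\|u_\gamma\|^2,\qquad
e^{\varepsilon|\gamma|}\|(Aw)_\gamma\|^2\le C\,\E\|(Au)_\gamma\|^2 .
\]
Sum over $\gamma$. Finally truncate $w$, using that $A$ is bounded in the weighted norm.
\end{proof}

\subsection{RANDOM FOLDING}

Let $\widehat G=G\rtimes\mathbb Z/2$, where the generator acts on $X$ as a reflection fixing $o$. Every reflection has two lifts to $\widehat G$, and both are involutions. The representation $\widehat\rho$ of $\widehat G$ induced from $\rho$ restricts to $\rho\oplus\rho'$ on $G$. It satisfies $\|\widehat\rho(g)\|^2\le e^{s|g|}$ for some $s=s(\rho)$.

By Millson \cite{Mi}, there is a closed hyperbolic manifold $\Lambda\backslash X$ with an embedded closed totally geodesic hypersurface. The group $\Lambda$ is unrelated to $\Gamma$. Move the lifts of this hypersurface by a uniformly random element of $\mathrm{Isom}(X)/\Lambda$, and call the resulting hyperplanes \emph{walls}. Distinct walls are more than $2\ell$ apart, for some fixed $\ell>0$. Give each wall $W$ three independent uniform marks: a positive side, a lift $r_W\in\widehat G$ of the reflection in $W$, and a sign $\eta_W=\pm1$. The marked configurations form a probability space $\Omega$, on which $\widehat G$ acts preserving the measure. Points of a wall are counted on its positive side.

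Given $g\in\widehat G$, let $W_1,\dots,W_l$ be the walls separating $o$ from $go$, in order. For $I=\{i_1<\dots<i_m\}$ put
\[
g_I=r_{W_{i_1}}\cdots r_{W_{i_m}}\,g .
\]
The point $g_Io$ is the endpoint of a broken geodesic of length $|g|$ that starts at $o$ and bends at the crossings in $I$. In particular $|g_I|\le|g|$. For $p\in[\frac12,1]$ define a Markov chain on $\widehat G$ as follows. From $g$, sample a new configuration, put each index in $I$ independently with probability $p$, and move to $g_I$.

\begin{lemma}\label{chain}
For every $s>0$ there are $\theta<1$, $C$ and $N_0$, independent of $p$, such that the chain $(g_N)$ started at $g$ satisfies
\[
\E e^{s|g_N|}\le2\exp(C\theta^N|g|)\qquad(N\ge N_0).
\]
\end{lemma}

\begin{proof}
Call a crossing of $[o,go]$ with a wall \emph{good} if its angle is at least $\pi/4$ and it is at distance at least $\ell$ from both ends. Bending at a good crossing saves a fixed length, because the two adjacent segments of length $\ell$ can be replaced by a geodesic. These savings add up over different crossings.

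We use the following large deviation theorem \cite{Ki}. For the geodesic flow of a closed hyperbolic manifold and a continuous function $f$, the Liouville measure of the set where the average of $f$ up to time $t$ differs from $\int f$ by a given amount decays exponentially in $t$. Apply it on $\Lambda\backslash X$ to a nonzero $f\ge0$ supported on vectors whose geodesic crosses the hypersurface within time $\pm\ell$ at an angle greater than $\pi/4$. It follows that the number of good crossings is at least $c|g|$, outside an event of exponentially small probability. Together with the binomial tail bound this gives, for large $|g|$,
\[
\mathbb P\big(|g_1|>(1-c_1)|g|\big)\le e^{-c_1|g|}.
\]
Choose $0<c\le c_1$ with $c(s+1)\le c_1/2$, and put $\theta=1-c$. For $0\le t\le s+1$ and large $|g|$,
\[
\E e^{t|g_1|}\le e^{\theta t|g|}\Big(1+e^{-c_1|g|}\big(e^{ct|g|}-1\big)\Big)\le e^{\theta t|g|+Ct}.
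\]
For bounded $|g|$ the last bound holds trivially. Iterating it, we obtain
\begin{equation}\label{drift}
\E e^{(s+1)|g_N|}\le C'\exp\big((s+1)\theta^N|g|\big).
\end{equation}

Fix $R$ with $C'e^{-R}\le\frac12$. If $|g|\ge\delta$, then with probability at least $c(\delta)$ there is a crossing of angle at least $\pi/4$ at distance between $\delta/3$ and $2\delta/3$ from $o$. So one step shortens $|g|$ by a fixed amount with a fixed probability, both depending only on $\delta$. Therefore $|g_N|\to0$ in probability, uniformly for $|g|\le R$. Choose $N_0$ so that $\E e^{s|g_{N_0}|}\le\frac32$ whenever $|g|\le R$. For arbitrary $g$ we then have
\[
\E e^{s|g_{N+N_0}|}\le\tfrac32+e^{-R}\,\E e^{(s+1)|g_N|},
\]
and \eqref{drift} completes the proof.
\end{proof}

\begin{lemma}\label{family}
Fix $\rho$. For each $N\ge1$ there are a tracial von Neumann algebra $\mathcal L_N$ and homomorphisms $\pi_z$, $z\in\mathbb C^*$, from $\Gamma$ to the invertible elements of $\mathcal L_N\otimes\mathrm{End}(\cV\oplus\cV)$, with the following properties. The trace is normalized, and the constants do not depend on $N$.
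\begin{enumerate}[label=\roman*.]
\item $\pi_z(\gamma)$ is a Laurent polynomial in $z$, and $\|\pi_z(\gamma)\|\le C_\gamma^N$ for $\frac12\le|z|\le2$.
\item $\pi_1(\gamma)=u_\gamma\otimes\widehat\rho(\gamma)$, where $u$ is a unitary representation.
\item If $|z|=1$, $\operatorname{Re}z\le0$ and $N\ge N_0$, then $\|\pi_z(\gamma)\|_2^2\le2\exp(C\theta^N|\gamma|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the group algebra $\mathbb C[\widehat G]$ set
\[
R_W(z)=\frac{1+z}2+\frac{1-z}2\,\eta_Wr_W .
\]
Then $R_W(z)R_W(z^{-1})=1$. For $x,y\in X$ let $b^\omega(x,y)$ be the ordered product of $R_W(z^{\pm1})$ over the walls separating $x$ from $y$, with exponent $+1$ when $y$ is on the positive side. The walls are dual to a tree, so
\[
b^\omega(x,y)b^\omega(y,x')=b^\omega(x,x'),\qquad g\,b^\omega(x,y)\,g^{-1}=b^{g\omega}(gx,gy).
\]
Define representations $\pi^{(N)}$ of $\widehat G$ on functions $F:\Omega^N\to\cV\oplus\cV$ recursively, by $\pi^{(0)}=\widehat\rho$ and
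\[
(\pi^{(N)}(g)F)(\omega,\cdot)=\pi^{(N-1)}\big(b^\omega(o,go)\,g\big)\,F(g^{-1}\omega,\cdot).
\]
The two identities above show that $\pi^{(N)}$ is multiplicative.

Expand $b^\omega(o,go)g=\sum_Ic_Ig_I$. Since $|g_I|\le|g|$ and the number of walls is bounded in terms of $|g|$, the operator $\pi^{(N)}(g)$ is a sum of at most $C_g^N$ terms $F\mapsto a\cdot F\circ\vartheta$. Here $a$ is a Laurent polynomial in $z$ with bounded measurable matrix coefficients, of norm at most $C_g^N$ for $\frac12\le|z|\le2$. The map $\vartheta$ has the form
\[
\vartheta(\omega_1,\dots,\omega_N)=(g^{-1}\omega_1,h_1^{-1}\omega_2,\dots,h_{N-1}^{-1}\omega_N),
\]
where $h_i\in\widehat G$ depends only on $\omega_1,\dots,\omega_i$. Such a map is a measure-preserving bijection.

Let $\mathcal L_N$ be the von Neumann algebra \cite{FM} of the countable equivalence relation generated by the maps $\vartheta$ that occur for $g\in\Gamma$. Let $\pi_z(\gamma)$ be the element with the same kernel as $\pi^{(N)}(\gamma)$. This gives (i), and (ii) holds because $R_W(1)=1$.

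The square of the $2$-norm of a kernel $a(y,y')$ is $\int\sum_{y'}\|a(y,y')\|_2^2\,dy$. The coefficient $c_I$ contains the factor $\prod_{i\in I}\eta_{W_i}$, and nothing else depends on the signs. Averaging over the signs therefore removes all cross terms:
\[
\|\pi^{(N)}(g)\|_2^2=\E\sum_I|c_I|^2\,\|\pi^{(N-1)}(g_I)\|_2^2 .
\]
For $|z|=1$ we have $|c_I|^2=p^{|I|}(1-p)^{l-|I|}$ with $p=(1-\operatorname{Re}z)/2$. Thus $\|\pi^{(N)}(g)\|_2^2\le\E e^{s|g_N|}$, and Lemma~\ref{chain} gives (iii).
\end{proof}

\subsection{THE TWISTED LAPLACIAN}

From now on $n\in\{3,5\}$, $\rho=\rho_k^\pm$, $D=\dim\cV$ and $n_0=(n-1)/2$. Let $H\in\mathfrak p$ generate a unit speed geodesic, put $a_t=\exp tH$, and let $M=\mathrm{Spin}(n-1)$ be the centralizer of $H$ in $K$. We need the following standard facts (see \cite{Ca} and \cite[Section 2]{MP}).

The restriction $\rho|_K$ is irreducible. The eigenspaces $\cV_j$ of $\rho(H)$, $j=-k,-k+1,\dots,k$, are irreducible and pairwise inequivalent under $M$. Let $P_j$ be their projections and $D_j$ their dimensions. For $n=5$, $D_j=(k+1)^2-j^2$ and $D\asymp k^3$.

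By the Plancherel theorem, $\mathcal H_\rho$ is the multiplicity-free direct integral of the unitary principal series $\pi_{j,\nu}$ induced from $\cV_j\otimes e^{i\nu}$, $\nu\ge0$. The Plancherel density is
\begin{equation}\label{planch}
m_j(\nu)=\begin{cases}c\,(\nu^2+j^2),&n=3,\\ c\,D_j(\nu^2+j^2)(\nu^2+(k+1)^2),&n=5.\end{cases}
\end{equation}
For $n=5$ the infinitesimal character of $\pi_{j,\nu}$ is $(i\nu,k+1,\pm j)$.

Fix $R>0$ and let $\Pi$ be the projection onto the components with $|j|,\nu\le R$. We extend it by zero to $L^2(G;\cV)$. It has the kernel $\cK(g^{-1}h)$, where
\begin{equation}\label{kernel}
\cK(h)=\frac1D\sum_{|j|\le R}\int_0^R\Phi_{j,\nu}(h)\,m_j(\nu)\,d\nu
\end{equation}
and $\Phi_{j,\nu}(h)$ is the compression of $\pi_{j,\nu}(h)$ to the $K$-type $\cV$. Sign conventions for $j$ and $\nu$ play no role below. In the rest of the paper, constants may depend on $R$ but not on $k$.

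\begin{lemma}\label{normal}
Under $f\mapsto F$, the componentwise Laplacian becomes the operator $\Delta_\rho$ on $\mathcal H_\rho$ that multiplies the component $(j,\nu)$ by $(j+i\nu)^2-n_0^2$.
\end{lemma}

\begin{proof}
The operator commutes with $G$, so it is enough to evaluate it on plane waves. Use upper half-space coordinates $(x,y)$, corresponding to $n_xa_{\log y}$, where $n_x=\exp\sum x_iN_i$ runs over the horospherical subgroup. The plane waves are $F(n_xa_{\log y})=y^{n_0+i\nu}v$ with $v\in\cV_j$. They correspond to $f=y^{n_0+i\nu+j}\rho(n_x)v$.

The operator $\sum\rho(N_i)^2$ commutes with $M$ and maps $\cV_j$ to $\cV_{j+2}$, so it is zero. Hence $f$ is harmonic in $x$. The claim now follows from $\Delta y^s=s(s-2n_0)y^s$.
\end{proof}

\begin{lemma}\label{decay}
Let $n=5$ and $\Xi(h)=(1+|h|)e^{-2|h|}$. Then $\int_G|\cK(h)|^2\,\Xi(h)\,dh=o(k^3)$.
\end{lemma}

\begin{proof}
Fix $|j|,\nu\le R$ and $r>0$. Since $\Phi_{j,\nu}(a_r)$ commutes with $M$, it acts on each $\cV_p$ by a scalar $\varphi_p$. Let $\kappa_\theta\in K$ be the rotation by $\theta$ in a plane containing the direction of $H$. In the compact picture of $\pi_{j,\nu}$, the $K$-type $\cV$ consists of the functions $\sqrt{D/D_j}\,P_j\rho(\kappa)^{-1}v$. Polar coordinates on $K/M=S^4$ give
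\[
D_p\varphi_p=\frac{3D}{4D_j}\int_0^\pi\Big(\frac{\sin\theta'}{\sin\theta}\Big)^{2+i\nu}\tr\big[P_p\,\rho(\kappa_\theta)P_j\,\rho(\kappa_{\theta'})^{-1}\big]\sin^3\theta\,d\theta ,
\]
where $\tan(\theta'/2)=e^r\tan(\theta/2)$.

Under $\mathfrak{so}(2,1)\oplus\mathfrak{so}(3)$ we have $\cV=\mathrm{Sym}^{2k}(\mathbb C^2\otimes\mathbb C^2)$. This is the sum, over $b=k,k-1,\dots$ with $b\ge0$, of the tensor product of two representations of spin $b$. Both $H$ and $\kappa_\theta$ act on the first factor. The trace above is therefore $\sum_{b\le k}(2b+1)d^b(\theta)d^b(\theta')$, where $d^b=d^b_{pj}$ is Wigner's function and $b\ge\max(|p|,|j|)$.

We use the standard properties of these functions \cite[Chapter III]{Vi}. In their three-term recurrence, the coefficient of $d^{b+1}$ in $(2b+1)\cos\theta\,d^b$ is
\[
\frac{\sqrt{((b+1)^2-p^2)((b+1)^2-j^2)}}{b+1}.
\]
So by the Christoffel--Darboux formula the trace equals
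\[
\frac{\sqrt{D_pD_j}}{k+1}\cdot\frac{d^{k+1}(\theta)d^k(\theta')-d^k(\theta)d^{k+1}(\theta')}{\cos\theta-\cos\theta'} .
\]

Put $t=\log\tan(\theta/2)$. Then $\sin\theta=\sech t$, the angle $\theta'$ corresponds to $t+r$, and $\cos\theta-\cos\theta'=\sinh r\sin\theta\sin\theta'$. Let $y_{b,p}(t)=\sqrt{b+1/2}\;d^b_{pj}(\theta)$. We obtain
\begin{equation}\label{phip}
\sqrt{D_p}\,|\varphi_p|\le\frac{C}{\sinh r}\big(|I_p^{k+1,k}|+|I_p^{k,k+1}|\big),
\end{equation}
where
\[
I_p^{b,b'}=\int_{\mathbb R}\Big(\frac{\sech(t+r)}{\sech t}\Big)^{i\nu}\sech t\,\sech(t+r)\;y_{b,p}(t)\,y_{b',p}(t+r)\,dt .
\]
The functions $y_{b,p}$ satisfy
\begin{gather}
\int y_{b,p}^2\sech^2t\,dt=1,\qquad\sum_py_{b,p}(t)^2=b+\tfrac12,\label{norms}\\
y_{b,p}''=\big(p^2+j^2+2pj\tanh t-b(b+1)\sech^2t\big)\,y_{b,p}.\label{ode}
\end{gather}

Let $\mathcal I_k(r)$ be the average over $p$ of $|I_p^{k+1,k}|+|I_p^{k,k+1}|$. By \eqref{norms} and Cauchy--Schwarz, $|I_p^{b,b'}|\le1$. For the same reason, any set $J\subseteq\mathbb R$ contributes at most $C\int_J\sech t\,\sech(t+r)\,dt$ to $\mathcal I_k(r)$. In particular,
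\begin{equation}\label{dom}
\mathcal I_k(r)\le C(1+r)e^{-r}.
\end{equation}

We claim that $\mathcal I_k(r)\to0$ for each fixed $r>0$. By the bound just noted, we may insert a smooth cutoff with compact support in $\mathbb R\setminus\{-r/2\}$, at an arbitrarily small cost. Let $y=y_{b,p}$ and $\tilde y=y_{b',p}(\cdot+r)$. On compact intervals, \eqref{norms} and \eqref{ode} show that their $L^2$ norms are $O(1)$ and those of their derivatives are $O(k)$. Moreover,
\[
(y'\tilde y-y\tilde y')'=\big(k^2(\sech^2(t+r)-\sech^2t)+O(k)\big)\,y\tilde y .
\]
The coefficient of $k^2$ vanishes only at $t=-r/2$. One integration by parts shows that the integral with the cutoff is $O(1/k)$, uniformly in $p$, $j$ and $\nu$. This proves the claim, uniformly for $|j|,\nu\le R$.

By \eqref{phip}, $|\Phi_{j,\nu}(a_r)|^2=\sum_pD_p|\varphi_p|^2\le Ck\,\mathcal I_k(r)/\sinh^2r$. By \eqref{planch}, $m_j(\nu)/D=O(k)$. The radial density of Haar measure is $c\sinh^4r$, so \eqref{kernel} gives
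\[
\int_G|\cK|^2\,\Xi\le Ck^3\int_0^\infty(1+r)\sup_{|j|,\nu\le R}\mathcal I_k(r)\,dr .
\]
The last integral tends to zero by \eqref{dom} and dominated convergence.
\end{proof}

Write $R_g$ for right translation by $g$. For $n=5$, call $\phi\in L^\infty(\Gamma\backslash X)$ \emph{tempered} if it is orthogonal to all eigenfunctions of $-\Delta$ on $\Gamma\backslash X$ with eigenvalue less than $4$. These eigenfunctions span a finite-dimensional space $\mathcal E$, which contains the constants.

\begin{lemma}\label{variance}
Let $n=5$, and let $\psi=R_{h_0}\phi$ with $\phi$ tempered and $h_0\in G$. Then, uniformly for $g$ in a compact set, the operator $B=\Pi\psi R_g\Pi$ satisfies $\Tr BB^*=o(D)$.
\end{lemma}

\begin{proof}
Expand $\phi$ in eigenfunctions. Then $\langle R_h\phi,\phi\rangle$ is a summable combination of tempered spherical functions, each of which is bounded by $C\Xi(h)$ \cite[Chapter VII]{Kn}. Hence $|\langle R_h\psi,\psi\rangle|\le C\Xi(h)$. The projection $R_g\Pi R_g^{-1}$ has kernel $\cK(g^{-1}\cdot g)$, so
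\[
\Tr BB^*=\int_G\tr\big[\cK(h)\,\cK(g^{-1}h^{-1}g)\big]\,\langle R_h\psi,\psi\rangle\,dh .
\]
Conjugation by $g$ changes $\Xi$ by a bounded factor. Apply Cauchy--Schwarz and Lemma~\ref{decay}.
\end{proof}

\subsection{A RIGIDITY LEMMA}

Fix $Y_0\ne0$ in the Lie algebra of the horospherical subgroup that fixes $\infty=\lim_{t\to+\infty}a_to$.

\begin{lemma}\label{rigid}
Let $\mu$ be a probability measure on $\Gamma\backslash G$ that is invariant under $\exp(\mathbb RY_0)$. Suppose that its images under the maps $x\mapsto xa_to$, $t\ge0$, have uniformly bounded densities on $\Gamma\backslash X$. Then $\mu$ is the Haar measure.
\end{lemma}

\begin{proof}
By Ratner's theorem \cite{Ra}, each ergodic component of $\mu$ is the invariant measure on a closed orbit $\Gamma gL$, where $L$ is a closed connected subgroup containing $\exp(\mathbb RY_0)$. Put $L'=gLg^{-1}$. Then $\Gamma\cap L'$ is cocompact in $L'$.

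The group $L'$ fixes no point of $X\cup\partial X$. Otherwise the discrete group $\Gamma\cap L'$, which has no parabolic elements, would be finite or would preserve a geodesic. The orbit $L'o$ would then lie within bounded distance of a geodesic, which is impossible because $L'$ has horocyclic orbits.

By \cite[Section 4.4]{CG}, a connected subgroup without such a fixed point is either $G$, or preserves a proper totally geodesic subspace $\Sigma$ and acts transitively on it. In the second case the image of $\Sigma$ in $\Gamma\backslash X$ is compact and has volume zero. Also $\partial\Sigma$ is the limit set of the finitely generated group $\Gamma\cap L'$, so only countably many $\Sigma$ occur. For $l\in L$, the point $gl\infty$ is the fixed point of a parabolic element of $L'$, and so it lies in $\partial\Sigma$.

The components of $\mu$ other than Haar measure are thus carried by the countably many sets $Z_\Sigma=\{\Gamma h\mid h\infty\in\partial\Sigma\}$. For $x\in Z_\Sigma$, the distance from $xa_to$ to the image of $\Sigma$ tends to zero. By the density bound, $\mu(Z_\Sigma)$ is at most a constant times the volume of any neighborhood of that image. Hence $\mu(Z_\Sigma)=0$.
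\end{proof}

\section{PROOF OF THE MAIN THEOREMS}

\begin{proof}[Proof of Theorem~\ref{persist}]
Let $c_0$ be as in Lemma~\ref{quasi}, and put $c_*=c_0^2/32$. This does not depend on $\rho$. We assume that $\dim_\Gamma\cN_{\rho\oplus\rho'}<2c_*\dim\rho$ and derive a contradiction. The other constants in this proof may depend on $\rho$, but not on $N$.

Let $\mathcal M$ be the tensor product of the algebra in Lemma~\ref{family} with the von Neumann algebra generated by $r(\Gamma)$. Let $\tau$ denote its normalized trace, and also the product of that trace with the usual trace on $E$. Put $A(z)=A_{\pi_z}$, as in \eqref{Api}.

The map $r(\gamma)\mapsto u_\gamma\otimes r(\gamma)$ extends to a trace-preserving embedding, and it carries $A_{\rho\oplus\rho'}$ to $A(1)$. By Lemma~\ref{model}, $A(1)^*A(1)-1$ is of trace class and the kernel of $A(1)$ has trace less than $c_*$. So there is $\eta\in(0,1)$, independent of $N$, such that the spectral projection $e$ of $A(1)^*A(1)$ for $[0,\eta)$ satisfies $\tau(e)<c_*$.

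For large $N$, apply Lemma~\ref{quasi} with $\varepsilon=C\theta^N$, the exponent in Lemma~\ref{family}(iii). Put $L=c_0\varepsilon^{-1/(n+1)}$. This grows exponentially with $N$. Let $E_0$ be the finite-dimensional span of the values of $w$, and let $\cG(z)$ be the compression of $A(z)^*A(z)+e$ to $E_0$. With $t=\min(e^{-L},1/\dim E_0)$, define
\[
h(z)=\tau\log(\cG(z)+t).
\]
We have $\cG=B^*B$, where $B(z)$ is the restriction to $E_0$ of the column $(A(z),e)$. Since $B$ is holomorphic,
\[
\partial\bar\partial h=\tau\Big[(\cG+t)^{-1}B'^*\big(1-B(\cG+t)^{-1}B^*\big)B'\Big]\ge0 .
\]
Thus $h$ is subharmonic. We estimate it in three ways.

\emph{On the annulus $\frac12\le|z|\le2$.} By Lemmas \ref{model}(i) and \ref{family}(i), $A(z)-\iota$ is the sum of an operator whose support has trace at most $CN^{n+1}$ and an operator of trace norm at most $C$. The same is then true of $\cG(z)-1$, and $\|\cG(z)\|\le C^N$. Hence
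\begin{equation}\label{upper}
h(z)\le\tau\log_+(\cG(z)+t)\le CN^{n+2}.
\end{equation}

\emph{At $z=1$.} Here $\cG(1)\ge\eta$ and $\|\cG(1)-1\|_1\le C$. Since $\log y\ge-|y-1|/\eta$ for $y\ge\eta$, we get $h(1)\ge-C$.

\emph{On the arc $|z|=1$, $\operatorname{Re}z\le0$.} For finitely supported $v$ put
\[
x(v)=\sum_\gamma v_\gamma\otimes\pi_z(\gamma^{-1})\otimes r(\gamma^{-1}).
\]
The terms are orthogonal in the $2$-norm, and $A(z)x(v)=x(Av)$. By Lemmas \ref{quasi} and \ref{family}(iii), the column $x=x(w)\in E_0\otimes\mathcal M$ satisfies
\[
\|x\|_2^2\le2,\qquad\|A(z)x\|_2^2\le2e^{-L},\qquad\|x\|_1\ge\|w_1\|\ge c_0 .
\]
The last inequality follows by pairing $x$ with $w_1\otimes1$.

Let $f$ be the spectral projection of $xx^*$ for $[c_0^2/4,\infty)$. The support of $x$ has trace at most $1$, so $c_0\le c_0/2+\sqrt{2\tau(f)}$. That is, $\tau(f)\ge4c_*$. Also $\|A(z)f\|_2^2\le Ce^{-L}$. By Chebyshev's inequality there is a projection $f'\le f$ with $\tau(f')\ge3c_*$ and $\|A(z)f'\|^2\le Ce^{-L}$. The projection $f'\wedge(1-e)$ has trace at least $2c_*$, and the quadratic form of $\cG(z)$ is at most $Ce^{-L}$ on its range. By min-max and \eqref{upper},
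\[
h(z)\le CN^{n+2}-2c_*L .
\]

Let $\varpi>0$ be the harmonic measure of the arc, seen from $1$, in the annulus slit along the arc. The three estimates give
\[
-C\le h(1)\le CN^{n+2}-2\varpi c_*L .
\]
This is false for large $N$.
\end{proof}

The next proposition is the step that distinguishes dimension five.

\begin{proposition}\label{average}
Let $n=5$, let $V_0\in L^\infty(\Gamma\backslash X)$ be real with mean zero, and let $\eta,R>0$. Then
\[
\Tr\mathbf 1_{(\eta,\infty)}\big(|\Pi V_0\Pi|\big)=o(D)\qquad(k\to\infty).
\]
\end{proposition}

\begin{proof}
Suppose not. After possibly replacing $V_0$ by $-V_0$, there are, along a sequence of $k$, equivariant projections $q_k\le\Pi$ with
\[
\Tr q_k\ge cD,\qquad q_kV_0q_k\ge\eta q_k .
\]
Put $\langle B\rangle_k=\Tr(q_kBq_k)/\Tr q_k$. By Cauchy--Schwarz and Lemma~\ref{variance},
\begin{equation}\label{vanish}
\langle(R_{h_0}\phi)\,R_g\rangle_k\to0
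\end{equation}
for tempered $\phi$ and $h_0\in G$, uniformly for $g$ in a compact set.

\emph{Step 1: a limit measure.} Let $\fg$ act by right derivatives, and let $(Y_b)$ be an orthonormal basis adapted to $\mathfrak k\oplus\mathfrak p$. The operator $-\sum Y_b^2$ is a linear combination of the Casimir operators of $G$ and $K$. On the range of $\Pi$ it equals $c_1k^2+O(k)$ for a constant $c_1$. Applying an element of $\fg$ commutes with the first Casimir operator and changes the $K$-type by a bounded amount. By induction,
\begin{equation}\label{deriv}
\|Y_{b_1}\cdots Y_{b_m}\Pi\|=O(k^m).
\end{equation}

Let $\mathcal A$ be the algebra spanned by the functions $\psi(x)P(\xi)$ on $\Gamma\backslash G\times\fg^*$, with $\psi$ smooth and $P$ a polynomial. Define $\Op(\psi P)=\psi\cdot P(Y/ik)$, with symmetric ordering. By \eqref{deriv},
\[
\Pi\Op(a)^*\Op(a')\Pi=\Pi\Op(\bar aa')\Pi+O(1/k).
\]
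So the limit of $\langle\Op(a)\rangle_k$ along a free ultrafilter is a positive functional $\ell$ on $\mathcal A$. It satisfies
\[
\ell(|\psi a|^2)\le\|\psi\|_\infty^2\,\ell(|a|^2),\qquad\ell(|\xi|^2|a|^2)=c_1\ell(|a|^2).
\]
Hence $\mathcal A$ acts by bounded commuting normal operators in the GNS representation. It follows that $\ell$ is integration against a compactly supported probability measure $\mu$.

\emph{Step 2: support and invariance.} Identify $\fg^*$ and $\fg$ with $\Lambda^2\mathbb R^{5,1}$. If $P$ is a $G$-invariant polynomial, then $\Op(P)$ is central. On the range of $\Pi$ the infinitesimal characters are $k(0,1,0)+O(1)$. So, on the support of $\mu$, the matrix $\xi$ has the characteristic polynomial of an infinitesimal rotation in a single plane. In the same way, the $K$-type $(k,k)$ forces the restriction of $\xi$ to $\mathbb R^5$ to have rank four. In particular $\xi\wedge\xi\ne0$.

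Let $\Pf$ be the Pfaffian, the cubic invariant of $\fg$. Its differential $Z(\xi)\in\fg$ is a nonzero constant times $*(\xi\wedge\xi)$. If $\xi$ has eigenvalues $\pm\lambda_1,\pm\lambda_2,\pm\lambda_3$, then those of $Z(\xi)$ are proportional to $\pm\lambda_2\lambda_3,\pm\lambda_1\lambda_3,\pm\lambda_1\lambda_2$. Therefore $Z(\xi)$ is nilpotent and nonzero on the support of $\mu$.

The operator $z_3=\Pf(Y/i)$ is central and symmetric. Its Harish-Chandra polynomial has degree three and is odd under the outer automorphism, so it is a multiple of the product of the three coordinates. On the component $(j,\nu)$, the operator $z_3$ thus acts as a constant times $\nu j(k+1)$, which is $O(k)$. Hence $k^{-2}\Pi[z_3,\Op(a)]\Pi=O(1/k)$. On the other hand,
\[
k^{-2}[z_3,\Op(a)]\,\Pi=-i\Op(Za)\,\Pi+O(1/k),
\]
where $(Za)(x,\xi)=\frac{d}{dt}\big|_{t=0}a(x\exp tZ(\xi),\xi)$. Therefore
\begin{equation}\label{inv}
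\int Za\,d\mu=0\qquad(a\in\mathcal A).
\end{equation}

Every nonzero nilpotent element of $\fg$ is $K$-conjugate to a positive multiple of $Y_0$. So $Z(\xi)=c(\xi)\operatorname{Ad}(\kappa)Y_0$, where $c(\xi)>0$ and $\kappa$ ranges over a coset $K(\xi)$ of the centralizer of $Y_0$ in $K$. Both depend continuously on $\xi$. Let $\tilde\psi(x,\xi)$ be the average of $\psi(x\kappa)$ over $\kappa\in K(\xi)$. Define a probability measure on $\Gamma\backslash G$ by
\[
\bar\mu(\psi)=\int\tilde\psi\,d\mu .
\]
It has the same projection to $\Gamma\backslash X$ as $\mu$.

For smooth $\psi$, both $\tilde\psi$ and $\tilde\psi/c$ can be approximated on $\Gamma\backslash G\times\operatorname{supp}_\xi\mu$ by finite sums $\sum_i\psi(x\kappa_i)P_i(\xi)$, uniformly together with their first derivatives in $x$. Since $\widetilde{Y_0\psi}=Z(\tilde\psi/c)$, equation \eqref{inv} shows that $\bar\mu$ is invariant under $\exp(\mathbb RY_0)$.

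\emph{Step 3: $\bar\mu$ is the Haar measure.} Polynomials on $\fg^*$ are spanned by the powers $\xi(Y)^m$, $Y\in\fg$. By \eqref{deriv} and the spectral theorem,
\[
\Big\|\Big[(Y/k)^m-\delta^{-m}\big(R_{\exp(\delta Y/k)}-1\big)^m\Big]\Pi\Big\|\le C\delta ,
\]
uniformly in $k$. Together with \eqref{vanish}, this gives $\int\phi(xh_0)P(\xi)\,d\mu=0$ for every smooth tempered $\phi$, every $h_0$ and every $P$. By the approximation in Step 2, $\bar\mu(R_{h_0}\phi)=0$.

It follows that the image of $\bar\mu$ under $x\mapsto xh_0o$ has a density in $\mathcal E$. Probability densities in a fixed finite-dimensional space of smooth functions are uniformly bounded. By Lemma~\ref{rigid}, $\bar\mu$ is the Haar measure.

Finally, write $V_0=V_1+V_2$, with $V_1\in\mathcal E$ and $V_2$ tempered. Then $V_1$ is smooth and has mean zero, so the limit of $\langle V_1\rangle_k$ is $\bar\mu(V_1)=0$. Also $\langle V_2\rangle_k\to0$ by \eqref{vanish}. This contradicts $\langle V_0\rangle_k\ge\eta$.
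\end{proof}

\begin{proof}[Proof of Theorem~\ref{small}]
Let $\overline V$ be the mean of $V$ on $\Gamma\backslash X$, and put $V_0=V-\overline V$. The two closed sets
\[
\{(j+i\nu)^2\mid j\in\mathbb Z+\epsilon,\ \nu\in\mathbb R\},\qquad\epsilon\in\{0,\tfrac12\},
\]
are disjoint. Choose $\epsilon$ so that the corresponding set omits $n_0^2+\overline V$, and let $k\in\mathbb N+\epsilon$. By Lemma~\ref{normal}, the operator $T_0=-\Delta_\rho+\overline V$ is invertible and commutes with $\Pi$. Moreover $\|T_0^{-1}\|\le C_0$ and, for large $R$, $\|T_0^{-1}(1-\Pi)\|\le2R^{-2}$. Both bounds are uniform in $k$.

Let $F\in\cN_\rho$. By elliptic regularity $F$ lies in the domain of $T_0$, and $F=-T_0^{-1}V_0F$. Therefore
\[
\|(1-\Pi)F\|\le2R^{-2}\|V_0\|_\infty\|F\|,
\]
\[
\|\Pi F\|\le C_0\|\Pi V_0\Pi F\|+C_0\|V_0\|_\infty\|(1-\Pi)F\| .
\]
Fix $R$ so large that these imply $\|F\|\le2C_0\|\Pi V_0\Pi F\|$. With $\eta=1/(4C_0)$, it follows that
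\[
\dim_\Gamma\cN_\rho\le\Tr\mathbf 1_{(\eta,\infty)}\big(|\Pi V_0\Pi|\big).
\]
For $n=5$ the right side is $o(D)$ by Proposition~\ref{average}. For $n=3$ it is at most $\Tr\Pi$, which is $O(1)$ by \eqref{planch} and \eqref{kernel}, while $D=2k+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{conf}]
If $\lambda$ were an eigenvalue, then after replacing $V$ by $V-\lambda$ we would have $\cN_1\ne0$. Theorem~\ref{persist}, applied to $\rho_k^+$, would contradict Theorem~\ref{small}.

For the corollary, let the metric be $e^{2f}$ times a hyperbolic one, and put $\phi=e^{(n-2)f/2}$. If $u$ is an $L^2$ eigenfunction on the universal cover with eigenvalue $\lambda$, then $\phi u\in L^2(\mathbb H^n)$ and
\[
\Big(-\Delta+\frac{\Delta\phi}\phi-\lambda e^{2f}\Big)(\phi u)=0 .
\]
This contradicts Theorem~\ref{main}.
\end{proof}

\begin{remark}\label{limits}
Theorem~\ref{persist} holds for every $n\ge3$, so the restriction on the dimension comes from Theorem~\ref{small} alone. For even $n$, the representation with highest weight $(k,\dots,k)$ is reducible under $K$, and the proof of Lemma~\ref{normal} does not apply. For odd $n\ge7$, the ratio $\Tr\Pi/D$ has order $k^{n-4}\ge k^3$, and we have no substitute for Lemma~\ref{variance}.
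\end{remark}

\end{document}
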